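# Deterministic fully dynamic shortest paths in $mn^{1/2+\varepsilon}$ worst-case time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$ we give a deterministic exact distance oracle for real-weighted digraphs without negative cycles. It supports vertex updates in $O(mn^{1/2+\varepsilon})$ worst-case time and queries in $O(\sqrt n)$ time. The best previous bounds, due to Karczmarz and Sankowski, were $\tilde O(mn^{4/5})$ and $\tilde O(n^{4/5})$. As a consequence, the whole distance matrix can be maintained deterministically in $O(n^{2.5+\varepsilon})$ worst-case time per update.

## 1. Introduction

We maintain a simple digraph with real edge lengths on a fixed set of $n$ vertices. A *vertex update* arbitrarily changes the edges incident to one vertex. A query asks for the exact distance between two vertices. We write $m$ for the current number of edges, or for $n$ if that is larger.

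**Previous results.** The best known oracle for sparse weighted digraphs is that of Karczmarz and Sankowski [KS]. It is deterministic, with $\tilde O(mn^{4/5})$ worst-case update time and $\tilde O(n^{4/5})$ query time. They also give a randomized trade-off whose update time approaches $mn^{3/4}$ as the query time approaches $n$.

For unweighted graphs, [KS] obtain $\tilde O(mn^{3/4})$ update time and $\tilde O(n^{3/4})$ query time. Roditty and Zwick [RZ11] obtain randomized *amortized* update time $\tilde O(m\sqrt n)$ with query time $O(n^{3/4})$. For reachability they obtain amortized update time $O(m\sqrt n)$ with query time $O(\sqrt n)$ [RZ08]. The recent algebraic oracle of [BKP] handles edge updates in unweighted graphs and has query time at least linear in $n$.

The full distance matrix can be maintained in $\tilde O(n^2)$ amortized time [DI]. The best worst-case bounds are $\tilde O(n^{2.5})$ by a Monte Carlo algorithm for graphs without negative cycles [Mao], and $\tilde O(n^{2+41/61})$ deterministically [CZ].

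**New results.**

**Theorem 1.** Fix $\varepsilon>0$.

**(a)** Suppose the graph never has a negative cycle (negative edges are allowed). For every $q$ with $\log n\le q\le\sqrt n$ there is a deterministic oracle with worst-case update time $O(mn^{1+\varepsilon}/q)$ and query time $O(q)$. In particular, we obtain
$$O(mn^{1/2+\varepsilon})\ \text{worst-case update time and}\ O(\sqrt n)\ \text{query time}.$$

Now suppose, as in [KS], that negative cycles may come and go, and that queries are asked only when there are none.

**(b)** The bounds of (a) are achieved by a Las Vegas oracle. Its answers are always correct, and each update meets the time bound with high probability, even against an adaptive adversary.

**(c)** There is a deterministic oracle with worst-case update time $O(mn^{2/3+\varepsilon})$ and query time $O(n^{2/3})$.

In all cases, preprocessing takes $O(mn^{1+\varepsilon})$ time and the space is $O(n^{2+\varepsilon})$. After a query, a shortest path $P$ can be reported in $O(|P|)$ time. Lengths are only added, subtracted and compared.

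The space is slightly more than the $\tilde O(n^2)$ of [KS]. Up to the factor $n^\varepsilon$, part (a) gives worst-case bounds for weighted distances that match the amortized bounds of [RZ08] for reachability. Querying all pairs after each update gives the following.

**Corollary 2.** The distance matrix of a real-weighted digraph without negative cycles can be maintained deterministically in $O(n^{2.5+\varepsilon})$ worst-case time per vertex update.

This improves [CZ], and matches Mao's randomized bound up to $n^\varepsilon$.

**Ideas and credit.** Like [ACK, PW, Kar, KS], we store paths with few edges so that no vertex lies on too many of them, weighting each path by the degree of its endpoint. Destroyed paths are repaired locally. The remaining shortest paths are covered by a small set of hubs, as in [UY]. There are three new ingredients.

1. Earlier structures remove a congested vertex and make it a hub. We instead give it a price exponential in its load, and cover the expensive paths by a hitting set. Stored paths that become expensive are rerouted. Exponential prices and rerouting come from packing algorithms [PST], and the set to reroute is chosen by ball growing [Awe].
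2. Paths with a bounded budget are recomputed without Bellman–Ford, from tables for a smaller budget. This uses source detection and hitting sets in the spirit of [RTZ].
3. Paths are stored as nested lists of constant depth. Loads, prices and hubs are all maintained deterministically without expanding the paths.

Worst-case bounds then follow by multi-level rebuilding, as in [Tho, PW].

## 2. Conventions

Replace each length $w(e)$ by the pair $(w(e),1)$, ordered lexicographically, and keep the notation $w$. In a graph without negative cycles, every shortest walk is then a simple path.

Fix a small constant $\eta>0$ and a parameter $1\le q\le n^{2/3}$. Put $B=\lceil n^\eta\rceil$ and $K=\lceil 2/\eta\rceil+1$. Let $h=B^k$ be the smallest power of $B$ that is at least $Bn/q$. Let $L$ be the largest integer with $B^L\le q$. Thus $k,K,L=O(1/\eta)$.

From now on $\tilde O$ hides polylogarithmic factors whose degree may depend on $\eta$. We assume that $n$ is large enough for all such factors to be at most $\sqrt B$. **The exponent in $B^{O(1)}$ is always an absolute constant, independent of $\eta$.** At the end we choose $\eta$ so that $B^{O(1)}\le n^\varepsilon$.

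We use one external result.

**Fact** ([Kar]; see [KS, §3.7]). In deterministic $\tilde O(m)$ worst-case time per vertex update, one can maintain whether the graph has a negative cycle. When it has none, one also obtains a potential $\phi$ with $w(uv)+\phi(u)-\phi(v)\ge0$ for all edges $uv$.

We also use the standard greedy hitting set.

**Lemma 3.** Let $x$ be a nonnegative vector on a ground set, and let $S_1,\dots,S_r$ satisfy $x(S_j)\ge\lambda>0$. A set of size at most $1+(\|x\|_1/\lambda)\ln r$ that meets every $S_j$ can be found in $\tilde O(\sum_j|S_j|)$ time.

*Proof.* Averaging with weights $x$ shows that some element lies in at least a $\lambda/\|x\|_1$ fraction of the sets not yet hit. Repeatedly choose a most frequent element. ∎

Sections 3–6 concern a fixed *snapshot* $G=(V,E)$, from which vertices are deleted in batches. Its lengths are nonnegative. This assumption is used only in Lemma 4 and is removed in Section 8.

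Define
$$\operatorname{vol}(v)=\deg(v)+\lceil |E|/n\rceil+1,\qquad M=\operatorname{vol}(V)=O(|E|+n),$$
where $\deg$ counts both incoming and outgoing edges. Note that $\operatorname{vol}(v)\ge M/(3n)$.

For a walk $W$, let $\chi_W(v)$ be the number of its edges that enter $v$, counted with multiplicity. For a vector $x$ on $V$, put $x(W)=\sum_v\chi_W(v)x_v$. This is additive under concatenation.

## 3. States

A *state* contains a set $D$ of deleted vertices and an integer vector $X\ge2$ on $V$. Both only grow. A walk is *alive* if it enters no vertex of $D$. It is *$i$-light* if it is alive and $X(W)\le B^i$. Only empty walks are $0$-light.

**Records.** A *record of rank $i$*, for $1\le i\le k$, is a list of *items* whose concatenation is a walk. Each item is an edge or a pointer to a nonempty record of rank $i-1$. There are no records of rank $0$.

We identify a record $W$ with its walk and write $|W|$ for its number of items. Each record stores its number of edges. A list is never changed or destroyed once created. Every record keeps back pointers to its occurrences as an item. Every vertex $v$ keeps, for each rank, back pointers to the items that are edges entering $v$.

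**Tables.** For $1\le i\le k$ and $1\le l\le K$ there is a table $d_{i,l}$ with one *entry* for each pair $(s,t)$. The *volume* of that entry is $\operatorname{vol}(t)$. An entry with a finite value has its own rank-$i$ record, called its *witness*. Tables are ordered lexicographically by $(i,l)$.

By convention, $d_{i,0}$ and $d_{0,l}$ denote the trivial table. It is $0$ on the diagonal, with empty witnesses, and $+\infty$ elsewhere. We maintain two invariants.

* **(I1)** For $l\ge1$, all $s$, and every $i$-light walk $P$ from $u$ to $t$,
$$d_{i,l}(s,t)\le d_{i,l-1}(s,u)+w(P).$$
* **(I2)** The witness of an entry $d_{i,l}(s,t)$ is an $s$–$t$ walk of length at most $d_{i,l}(s,t)$.

In particular, $d_{i,1}(s,t)\le w(P)$ for every $i$-light $s$–$t$ walk $P$. Increasing $D$ or $X$ preserves both invariants.

An entry is *broken* if its value is $-\infty$ or its witness is not alive. In the initial state $D=\emptyset$, $X\equiv2$, there are no records, and all entries equal $-\infty$.

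**Loads.** A rank-$i$ record created for the pair $(s,t)$ has *weight* $\operatorname{vol}(t)/B^i$ while it is a witness. After it is replaced, it keeps the smaller weight $\operatorname{vol}(t)/B^{i+1}$. Define
$$\operatorname{load}(v)=\sum_W \operatorname{weight}(W)\,\chi_W(v),$$
where the sum is over all records.

A *session* enlarges $D$ and then repairs all broken entries. Every state we use arises from the initial one by at most $L+1$ sessions. We will prove that the following bounds hold throughout.

* **(B1)** Every record has at most $F$ items, where $B\le F=\tilde O(B)$. Hence a rank-$i$ record has at most $F^i=\tilde O(B^i)$ edges.
* **(B2)** $\operatorname{load}(v)\le (L+1)MB^2\ln n\le MB^3$ for every $v$.

Every rank-$i$ record has weight at least $B^{-i-1}$, so (B2) implies
$$\sum_{W\text{ of rank }i}\chi_W(v)\le MB^{i+4}\qquad\text{for every }v. \tag{1}$$

## 4. Recomputing entries locally

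The next lemma serves in place of a min-plus product of a vector with a table.

**Lemma 4.** Let $i\ge0$, and suppose no entry of the tables $d_{i,l}$ is broken. Given $Q\subseteq V$ and values $a(z)>-\infty$ for $z\in Q$, in $\tilde O(B\operatorname{vol}(Q))$ time we can compute values $g(t)$ for $t\in Q$ such that:

1. each finite $g(t)$ equals $a(z)+d_{i,l}(z,t)$ for some known $z\in Q$ and $l$;
2. $g(t)\le a(v_0)+w(P)$ for every $i$-light walk $P$ in $G[Q]$ from a vertex $v_0$ to $t$.

*Proof.* For $i=0$ take $g=a$. Otherwise write $\operatorname{key}_l(z,v)=a(z)+d_{i,l}(z,v)$.

The algorithm works in rounds $l=1,2,\dots$. Round $l$ has a set $Z_l$ of *centres* and at most $|Q|$ *seeds* $(z,v)\in Z_l\times Q$. Initially $Z_1=Q$, and the seeds are the pairs $(z,z)$.

In round $l$, each $v\in Q$ starts with an empty set $C(v)$. Put each seed $(z,v)$ into a priority queue with priority $\operatorname{key}_l(z,v)$. Repeatedly extract a pair $(z,v)$ of minimum priority $\rho$. If $z\notin C(v)$ and $|C(v)|<B$, *accept* the pair. This means that we add $z$ to $C(v)$ and, for each edge $vv'$ of $G[Q]$, insert $(z,v')$ with priority $\max\{\rho,\operatorname{key}_l(z,v')\}$. The extracted priorities are nondecreasing, and the round takes $\tilde O(B\operatorname{vol}(Q))$ time.

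Call $C(v)$ *full* if it has $B$ elements. If no set is full, stop. Otherwise let $Z_{l+1}\subseteq Z_l$ be a greedy hitting set for the full sets. For each full $C(v)$, create one seed $(z,v)$ with $z\in C(v)\cap Z_{l+1}$. Since $|Z_l|\ge B$, Lemma 3 gives
$$|Z_{l+1}|\le 1+(|Z_l|/B)\ln n\le |Z_l|/\sqrt B.$$
So we stop by round $K$. Let $g(t)$ be the smallest key of a pair accepted at $t$ in any round. Property 1 is immediate.

For property 2, let $P=v_0\dots v_r$ and $\lambda_j=a(v_0)+w(v_0\dots v_j)$. The $\lambda_j$ are nondecreasing because lengths are nonnegative. Call a seed $(z,v_j)$ of round $l$ *good* if $\operatorname{key}_{l-1}(z,v_j)\le\lambda_j$. The seed $(v_0,v_0)$ of round 1 is good.

For a good seed $(z,v_j)$, invariant (I1) gives $\operatorname{key}_l(z,v_{j'})\le\lambda_{j'}$ for all $j'\ge j$. Follow $z$ along $P$ from $v_j$. Suppose $(z,v_{j'})$ is inserted with priority at most $\lambda_{j'}$, as is true for $j'=j$. Its first extraction then has priority at most $\lambda_{j'}$, and there are two cases.

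* The pair is accepted. If $j'=r$, then $g(t)\le\lambda_r$. Otherwise $(z,v_{j'+1})$ is inserted with priority at most $\lambda_{j'+1}$, and we continue.
* The set $C(v_{j'})$ is already full. All its members were accepted with priority, and hence key, at most $\lambda_{j'}$. So round $l+1$ has a good seed at $v_{j'}$.

The second case cannot occur in the last round. Hence $g(t)\le\lambda_r$. ∎

**Lemma 5.** Fix $i,l\ge1$, a source $s$, a set $Q\subseteq V$, and a vector $\hat y$ with $0<\hat y\le X$. Suppose no entry of an earlier table is broken, and no entry $d_{i,l}(s,u)$ with $u\notin Q$ is broken. In $\tilde O(B^2\operatorname{vol}(Q))$ time we can compute values $g(t)$ for $t\in Q$ such that:

1. $g(t)\le d_{i,l-1}(s,u)+w(P)$ for every $i$-light walk $P$ from any vertex $u$ to $t$.
2. Each finite $g(t)$ comes with a list representing an alive $s$–$t$ walk of length at most $g(t)$. The list begins with a copy of the witness list of an entry $d_{i,l}(s,u)$ with $u\notin Q$, or of an entry $d_{i,l-1}(s,u)$. The rest consists of at most $2B$ current witnesses of rank $i-1$ and at most $2B$ edges. The heads of these edges have total $\hat y$-value at most $2B^i$.

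*Proof.* Put $\gamma_v=\lceil \hat y_v/B^{i-1}\rceil\ge1$. Define $g_0(u)=d_{i,l}(s,u)$ for $u\notin Q$ and $g_0(u)=d_{i,l-1}(s,u)$ for $u\in Q$. These values are read only when needed.

For $j=1,\dots,2B$ and $v\in Q$, put
$$a_j(v)=\min_{uv\in E}\big(g_{j-\gamma_v}(u)+w(uv)\big),$$
except that $a_j(v)=\infty$ if $v\in D$ or $\gamma_v>j$. On $Q$, let $g_j$ be the output of Lemma 4 for rank $i-1$ and input $a_j$. Outside $Q$, let $g_j=\infty$. Finally put $g(t)=\min_{0\le j\le 2B}g_j(t)$.

Tracing back the minimizers, and omitting empty witnesses, gives the lists in property 2. The edges used satisfy $\sum\gamma_v\le2B$, which gives the stated bounds. The running time follows from Lemma 4 and (B1).

For property 1, let $u'$ be the last vertex of $P$ outside $Q$, or the first vertex of $P$ if there is none. By (I1) in the first case and by definition in the second,
$$g_0(u')\le d_{i,l-1}(s,u)+w(P[u,u']).$$

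Split the rest of $P$ greedily as $e_1P_1\cdots e_rP_r$. Here each $e_j$ is an edge, and each $P_j$ is the longest possible $(i-1)$-light subwalk, possibly empty. Every $P_j$ lies in $G[Q]$.

By maximality, $X(P_je_{j+1})>B^{i-1}$ for $j<r$, so $r\le B$. The values $\gamma_v$ at the heads of $e_1,\dots,e_r$ therefore sum to at most $r+X(P)/B^{i-1}\le2B$. Apply the definition of $a_j$ to each edge and Lemma 4(2) to each subwalk, in order. This gives $g(t)\le g_0(u')+w(P[u',t])$. ∎

## 5. A session

A session first adds a set $D'$ to $D$. It finds the broken entries by following back pointers from $D'$. In the first session, $D'=\emptyset$ and all entries are broken. Let $N$ be the total volume of the broken entries. Always $N\le kKnM$.

### 5.1 Prices and steps

Put $\tau=MB^2$. Let $\mu_v$ be the signed change in $\operatorname{load}(v)$ since the session began, and put
$$y_v=e^{\mu_v/\tau}.$$
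The *price* of a rank-$i$ record is
$$p(W)=\frac{y(W)}{B^i}+\frac{|W|}{B}.$$
The price of an entry is that of its witness, or $0$ if it has none.

The algorithm works with estimates $\hat y$ and $\hat p$, constructed in Section 5.3. They are exact at the start of the session, and before every step they satisfy
$$\hat y_v=(1\pm O(1/B))\,y_v,\qquad \hat y_v\le X_v,\qquad |\hat p(W)-p(W)|=O\big((p(W)+1)/B\big). \tag{2}$$
For a broken entry we put $\hat p=\infty$. For any other entry, $\hat p$ is the estimate for its witness, or $0$ if it has none.

**Thresholds.** Let $\kappa\ge10$ bound all prices at the start of the session, when $y\equiv1$. Number the tables $\alpha=1,\dots,kK$ in order, and define
$$J=\lceil\log_2M\rceil+2,\quad \theta_0=\kappa,\quad c_\alpha=10\theta_{\alpha-1},\quad \theta_\alpha=Jc_\alpha,\quad\theta^*=\theta_{kK}.$$

We will see that each new record has price at most $\theta^*$ when it is chosen, and hence has at most $\theta^*B$ items. So the first session can use $\kappa=10$, and each later session can use $\kappa=2(\theta^*)^k$, with $\theta^*$ taken from the preceding session. There are at most $L+1$ sessions, so all these numbers are $\tilde O(1)$. In (B1) we take $F=\theta^*B$, with the $\theta^*$ of session $L+1$.

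For an unbroken entry and any $\theta\le\theta^*$, (2) gives
$$\hat p\le\theta\ \Rightarrow\ p\le\theta+1,\qquad \hat p>\theta\ \Rightarrow\ p>\theta-1.$$

**Steps.** An entry of table $\alpha$ is *bad* if $\hat p>\theta_\alpha$. While a bad entry exists, perform the following step.

1. Take the first table $\alpha=(i,l)$ that has a bad entry, and let $s$ be the source of such an entry.
2. Let $Q_j$ be the set of $t$ for which the entry $d_{i,l}(s,t)$ has $\hat p>jc_\alpha$. Find the largest $j\in\{1,\dots,J-1\}$ with $\operatorname{vol}(Q_j)\le2\operatorname{vol}(Q_{j+1})$.
3. Apply Lemma 5 with $Q=Q_j$.
4. For each $t\in Q_{j+1}$, *replace* the entry: set $d_{i,l}(s,t)\leftarrow\max\{d_{i,l}(s,t),g(t)\}$ and retire its old witness, if any. If $g(t)$ is finite, make the computed list a new record and the entry's witness.
5. Update the estimates.

The index $j$ exists because $Q_J\ne\emptyset$ and $2^{J-1}>M$. The hypotheses of Lemma 5 hold because broken entries have $\hat p=\infty$.

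A step preserves (I2). It also preserves (I1). Where a replaced entry occurs on the left, both its old value and $g(t)$ satisfy the inequality. Where it occurs on the right, its value has not decreased. A replaced entry is unbroken for the rest of the session.

### 5.2 Bounding the replacements

Let $R$ be the total volume of the entries replaced so far in the session, counted with repetition.

**Lemma 6.** Suppose (2) held before each step made so far. Then (B1) and (B2) hold, and $R=\tilde O(N)$. Moreover, the total variation of $y$, summed over vertices and steps, is $\tilde O(N/\tau)$.

*Proof.* Consider one step, with all prices evaluated just before it. Write $c=c_\alpha$.

*New witnesses are cheaper.* The copied prefix of a new list has price at most $jc+1$. Indeed, it belongs either to an entry outside $Q_j$ or to an earlier table, and earlier tables have no bad entries. For the same reason, the appended rank-$(i-1)$ witnesses contribute at most $2(\theta_{\alpha-1}+1)$ to $y(W)/B^i$. The appended edges contribute at most $4$, since $y\le2\hat y$. The appended items add at most $4$ to $|W|/B$. Hence
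$$p^{\rm new}\le jc+2\theta_{\alpha-1}+11\le(j+0.4)c\le\theta^*. \tag{3}$$
This proves (B1). On the other hand, an unbroken entry in $Q_{j+1}$ has
$$p^{\rm old}\ge(j+1)c-1\ge(j+0.9)c. \tag{4}$$

*A potential.* Define
$$\Phi=\tau\sum_vy_v+\sum_{\text{witnesses }W}\operatorname{vol}(t_W)\frac{|W|}{B},$$
where $t_W$ is the target of the entry that $W$ witnesses.

The step changes $\mu_v$ by $\Delta_v^+-\Delta_v^-$, where $\Delta_v^+$ comes from new witnesses and $\Delta_v^-$ from retired ones. By (B1), $\Delta_v^\pm=\tilde O(M)\le\tau/B$. Since $e^x-1\le x+x^2$ for $|x|\le1$, the quantity $\tau y_v$ changes by at most
$$y_v\big((1+1/B)\Delta_v^+-(1-1/B)\Delta_v^-\big).$$
A retired witness loses a $1-1/B$ fraction of its weight. Summing over $v$ and including the second term of $\Phi$ gives
$$\Delta\Phi\le\sum_{t\in Q_{j+1}}\operatorname{vol}(t)\big((1+1/B)\,p_t^{\rm new}-(1-2/B)\,p_t^{\rm old}\big).$$

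For a broken entry, the bracket is at most $2\theta^*$. For an unbroken entry, (3) and (4) bound it by $-c/2+3\theta^*/B\le-2\kappa$. At most $N$ of the replaced volume was broken. Writing $\Phi_0$ for the value at the start of the session, we get
$$\Phi-\Phi_0\le(2\theta^*+2\kappa)N-2\kappa R.$$

For a lower bound, use $\tau(y_v-1)\ge\mu_v$. Thus $\Phi-\Phi_0$ is at least $\sum_v\mu_v$ plus the change in the second term of $\Phi$. This expression is a sum of net contributions of individual records. A contribution is negative only if the record was a witness at the start and has since been retired. Such a record contributes at least $-\operatorname{vol}(t_W)$ times its initial price. Therefore
$$\Phi-\Phi_0\ge-\kappa R,\qquad\text{and likewise}\qquad \sum_v\mu_v\ge-\kappa R.$$
Comparing the two bounds on $\Phi-\Phi_0$ gives $R\le(2\theta^*/\kappa+2)N=\tilde O(N)$.

*Variation and loads.* In one step, the increases of the coordinates of $y$ sum to at most
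$$\frac2\tau\sum_vy_v\Delta_v^+\le \frac{2\theta^*\operatorname{vol}(Q_{j+1})}{\tau}.$$
So the total increase is at most $2\theta^*R/\tau$. The total decrease equals the total increase plus $\sum_v(1-y_v)$, and
$$\sum_v(1-y_v)\le-\sum_v\mu_v/\tau\le\kappa R/\tau.$$
This bounds the variation.

Finally, $y_v\le1+\tilde O(N/\tau)=1+\tilde O(n/B^2)\le n$, so $\mu_v\le\tau\ln n$. Summing over at most $L+1$ sessions gives (B2). ∎

### 5.3 Maintaining the estimates

**Lemma 7.** The estimates (2) can be maintained in total time $B^{O(1)}N$ per session.

*Proof.* We use induction on the steps. If (2) held before every step so far, then Lemma 6 and (1) hold after the latest step. We use them to restore (2). All counters below are private to the session and are kept in dictionaries with default values, so they need no initialization.

*Passing weights down.* Every record has a signed buffer, initially zero. Each change in a record's weight is added to its buffer. When the buffer of a rank-$i$ record reaches absolute value at least $B^{-i-4}$, we empty it by passing its content to every item. An item that is a record adds the amount to its own buffer. An edge entering $v$ adds it to a counter $\tilde\mu_v$.

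When no buffer needs emptying, (1) gives
$$|\mu_v-\tilde\mu_v|=\Big|\sum_W\operatorname{buffer}(W)\chi_W(v)\Big|\le kM\le\tau/B.$$

Let $A_i$ be the sum of the absolute amounts ever added to rank-$i$ buffers. Then $A_i\le2R/B^i+FA_{i+1}$ with $A_{k+1}=0$, so $A_i=\tilde O(R/B^i)$. There are at most $A_iB^{i+4}$ emptyings at rank $i$, and each costs $\tilde O(B)$. The total is $\tilde O(RB^5)$.

*Publishing vertex prices.* Initially $\hat y_v=1$, which counts as a publication. After a step, if $\tilde\mu_v$ has moved by at least $3\tau/B$ since the last publication, we publish $\hat y_v=e^{\tilde\mu_v/\tau}$, rounded with relative error at most $1/B$. The exponent is $O(\log n)$ in absolute value, so $O(\log n)$ bits suffice. This ensures $\hat y_v=(1\pm O(1/B))y_v$.

Between consecutive publications, the net change of $\mu_v$ has absolute value between $\tau/B$ and $8\tau/B$. Thus $y_v$ changes by $\Omega(y_v/B)$, while $\hat y_v$ changes by $O(y_v/B)$. Let $u_v^+$ and $u_v^-$ be the total increase and total decrease of $\hat y_v$ in the session. Lemma 6 now gives
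$$\|u^+\|_1+\|u^-\|_1=\tilde O(N/\tau). \tag{5}$$

We keep
$$X_v=X_v^{\rm start}+\lfloor u_v^+\rfloor,$$
where $X^{\rm start}$ is the vector at the start of the session. Since $X_v^{\rm start}\ge2$, we have $X_v\ge1+u_v^+\ge\hat y_v$.

*Passing prices up.* Do the following separately for $u=u^+$ and $u=u^-$. Both vectors only increase. Every vertex and every record has a value $\tilde u$, and for a vertex $\tilde u(v)=u_v$.

For each rank $i$ in which it can occur, a vertex or record also keeps its last *announced* value, initially zero. When $\tilde u$ exceeds that value by at least $B^{i-3}$, it announces $\tilde u$ along all its back pointers to rank-$i$ records. For a record $W$, including a newly created one, $\tilde u(W)$ is the sum of the announced values of its items. Here an edge stands for its head.

Clearly $\tilde u(W)\le u(W)$. The maximum error $e_i$ at rank $i$ satisfies $e_i\le F(e_{i-1}+B^{i-3})$, with $e_0=0$. Hence
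$$0\le u(W)-\tilde u(W)\le\tilde O(B^{i-2})\le B^{i-1}. \tag{6}$$

Each message to a rank-$i$ record raises its value by at least $B^{i-3}$. By (1), the values of all rank-$i$ records sum to at most $\|u\|_1MB^{i+4}$. By (5), the number of messages is therefore $O(\|u\|_1MB^7)=\tilde O(NB^5)$.

Finally, put
$$\hat p(W)=\frac{(\text{number of edges of }W)+\tilde u^+(W)-\tilde u^-(W)}{B^i}+\frac{|W|}B.$$
Since $\hat y=1+u^+-u^-$, the bound (6) gives (2). ∎

**Lemma 8.** Every session terminates with no broken entries. The first session takes $B^{O(1)}nM$ time. A later session that deletes $D'\neq\emptyset$ takes $B^{O(1)}|D'|Mh$ time. The space used is $B^{O(1)}n^2$.

*Proof.* Each step increases $R$, so Lemma 6 gives termination. At that point no entry is bad, so none is broken.

For each table $\alpha$ and each source, keep the entries with $\hat p>c_\alpha$ in a search tree ordered by $\hat p$. Also keep the bad entries in a queue ordered by table. Since $c_\alpha>\kappa$, these structures initially contain only the broken entries. Each change of an estimate costs $\tilde O(1)$ to record.

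A step finds $Q_j$ by scanning one tree from the top. Apart from updating estimates, it costs $B^{O(1)}\operatorname{vol}(Q_j)\le B^{O(1)}\operatorname{vol}(Q_{j+1})$. By Lemmas 6 and 7, all steps together cost $B^{O(1)}N$.

In the first session $N=kKnM$. In a later session, each broken witness contributes at least $\operatorname{vol}(t)/h$ to the load of some vertex of $D'$. So $N\le|D'|hMB^3$ by (B2). By (1), finding these witnesses follows $O(|D'|MhB^4)$ back pointers.

Each record is created by a replacement of volume at least $M/(3n)$, and $R=\tilde O(nM)$. So there are $\tilde O(n^2)$ records, each of size $\tilde O(B)$. The scratch space of a step is $B^{O(1)}M$ and is reused. ∎

## 6. Hubs

The table $d_{k,1}$ handles shortest paths $P$ with $X(P)\le h$. We now construct a small set that handles the others.

**Lemma 9.** Within the bounds of Lemma 8, we can maintain a set $H$ of size $\tilde O(n/h)\le q$ with the following property. After each session, $H$ meets every rank-$k$ record $W$ that is a simple path and has $X(W)\ge h/2$.

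*Proof.* We maintain a nondecreasing vector $\zeta\ge X$ with $\|\zeta\|_1=\tilde O(n)$. Initially $\zeta=X$. Every nonempty record $W$ has a *representative* $r(W)$, which is a vertex that $W$ enters. After session number $j$, we require
$$\zeta_{r(W)}\ge X(W)-jF^i/B\qquad\text{for every nonempty simple record $W$ of rank }i. \tag{7}$$

At the end of session $j$, first add $\lfloor u^+\rfloor$ to $\zeta$. This restores $\zeta\ge X$, and by (5) it adds $O(n)$ to $\|\zeta\|_1$.

Call a nonempty record *dirty* if it is new or has $\tilde u^+(W)>0$. By Lemma 6 and the message count in Lemma 7, there are $B^{O(1)}N$ dirty records. For any other nonempty record of rank $i$, (6) shows that $X(W)$ grew by at most $B^{i-1}\le F^i/B$. So (7) holds for it.

Process the dirty records by rank, for $i=1,\dots,k$. For a dirty $W$ of rank $i$, let $S_W$ be the set of representatives of its items, where an edge is represented by its head. If $W$ is simple, its items are simple and their representatives are distinct. Applying $\zeta\ge X$ and (7) for rank $i-1$ to its at most $F$ items gives
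$$\zeta(S_W)\ge X(W)-jF^i/B.$$

Group all the sets $S_W$ of this rank by the power of two $\lambda$ with $\lambda/2<\zeta(S_W)\le\lambda$. There are $O(\log n)$ groups. For each group, Lemma 3 gives a hitting set of size $O(\|\zeta\|_1\log n/\lambda)$. Choose $r(W)$ in the intersection of $S_W$ with its group's hitting set. After all these hitting sets are computed, raise $\zeta$ to at least $\lambda$ on the hitting set of group $\lambda$.

This establishes (7) for rank $i$, and multiplies $\|\zeta\|_1$ by $O(\log^2n)$. It happens at most $k(L+1)$ times, so $\|\zeta\|_1=\tilde O(n)$. The time is $\tilde O(B)$ per dirty record.

Put $H=\{v:\zeta_v\ge h/4\}$. Since $(L+1)F^k/B=\tilde O(h/B)\le h/4$, the claim follows from (7). ∎

The next exchange argument adapts one from [KS, §3.5].

**Lemma 10.** Consider a state after a session, and suppose $G-D$ has no negative cycle. For $s,t\notin D$, we have $d_{k,1}(s,t)\ge\operatorname{dist}_{G-D}(s,t)$. Moreover, either equality holds or some shortest $s$–$t$ path in $G-D$ meets $H$.

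*Proof.* The inequality follows from (I2), since no entry is broken. Assume that $t$ is reachable from $s$. Among the shortest $s$–$t$ paths, choose $P$ to minimize $X(P)$.

If $X(P)\le h$, then (I1) gives equality. If $P$ enters a vertex $v$ with $X_v>h/2$, then $v\in H$ because $\zeta\ge X$.

Otherwise $P$ has a prefix $P'$, ending at some vertex $v$, with $h/2<X(P')\le h$. By (I1) and (I2), the witness $W$ of $d_{k,1}(s,v)$ is a shortest $s$–$v$ walk in $G-D$. In particular it is simple. Replacing $P'$ by $W$ gives another shortest $s$–$t$ path. By the choice of $P$, we have $X(W)\ge X(P')>h/2$. So $W$ meets $H$ by Lemma 9. ∎

## 7. Proof of Theorem 1(a)

Number the updates $1,2,\dots$, and let time $0$ be the preprocessing. Maintain a potential $\phi$ using the Fact.

**Snapshots.** To take a snapshot $G$, copy the current graph and make its lengths nonnegative using $\phi$. Table values are converted back to the original lengths when queried.

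Next, $\lceil8q\ln n\rceil$ times, choose a vertex of maximum remaining degree and remove its edges from the copy. Let $S$ be the set of chosen vertices. Taking a snapshot costs $\tilde O(m)$ time.

Removing these edges is a variant of a device in [Kar, KS], and lets us state bounds in terms of the current $m$. Consider any moment at most $4q$ updates later, when the graph has at most $m$ edges. All but at most $m$ edges of the copy are incident to the at most $4q$ vertices updated in between. So each greedy choice multiplies the excess of the number of edges over $m$ by at most $1-1/(4q)$. The final excess is less than $1$. Hence $M=O(m)$ at every such moment.

**Jobs.** There are levels $j=L,\dots,0$. At each time $T$ divisible by $B^j$, level $j$ starts a job that produces a state with timestamp $T$.

* A level-$L$ job immediately takes a snapshot, and then runs a first session on it.
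* A job at level $j<L$ takes the most recently finished state of level $j+1$. It runs one session on that state, deleting all vertices updated after the state's timestamp and up to time $T$.

The session is spread evenly over updates $T,\dots,T+B^j-1$. Within an update, levels are served from $L$ down to $0$. The jobs of time $0$ are completed during preprocessing.

At any time, the most recently finished state of level $j+1$ has a timestamp fewer than $2B^{j+1}$ updates old. So a level-$j$ job deletes at most $2B^{j+1}$ vertices. Every snapshot in use is at most $\sum_{j\le L}2B^j\le4q$ updates old. Every state arises from at most $L+1$ sessions, as required.

A job must not modify the state it starts from. It therefore records its writes in a private search tree keyed by memory address. A read consults that tree and then the trees of its at most $L$ ancestors. This costs a factor $O(\log n)$. We retain only the running jobs, the latest state of each level, and their ancestors. These are $O(L^2)$ states, so the space is $B^{O(1)}n^2$.

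By Lemmas 8 and 9, level $L$ costs $B^{O(1)}nm/B^L$ per update. Every other level costs $B^{O(1)}mh$ per update. Both bounds are $B^{O(1)}mn/q$, because $B^L>q/B$ and $h\le B^2n/q$.

**Queries.** The level-$0$ job finishes within the update that starts it. In the resulting state, $D$ is the set of all vertices updated since the snapshot. Thus $G-D$ is a subgraph of the current graph, and it contains every current path that avoids $D\cup S$.

Put $U=H\cup D\cup S$, so that $|U|=O(q\log n)$. At the end of each update, use $\phi$ and Dijkstra's algorithm to compute shortest-path trees to and from every vertex of $U$ in the current graph. This takes $\tilde O(mq)$ time. Answer a query $(s,t)$ by
$$\min\Big\{d_{k,1}(s,t),\ \min_{v\in U}\big(\operatorname{dist}(s,v)+\operatorname{dist}(v,t)\big)\Big\},$$
omitting the first term if $s$ or $t$ is in $D$.

No term is smaller than the true distance. If some shortest path meets $U$, the second term is exact. Otherwise all shortest paths lie in $G-D$ and avoid $H$, so the first term is exact by Lemma 10.

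A shortest path is read from the two trees or obtained by expanding the witness. Lists are immutable and can be linked by direct pointers. They have constant nesting depth and nonempty items, so expansion takes time linear in the number of edges.

**Total time.** The worst-case update time is
$$B^{O(1)}\,m\,(n/q+q),$$
and the query time is $O(q\log n)$. Preprocessing takes $B^{O(1)}mn$ time, including $n$ vertex updates to initialize the Fact. For $q\le\sqrt n$, the term $n/q$ dominates. Run the construction with $q/\log n$ in place of $q$, and take $\eta$ to be a sufficiently small constant multiple of $\varepsilon$. This proves (a). ∎

## 8. Negative cycles: proof of Theorem 1(b) and (c)

We now take snapshots without reweighting. The jobs run at all times. We skip the Dijkstra computations whenever the Fact reports a negative cycle. Snapshots may contain negative edges and cycles, but nonnegativity was used only in the proof of Lemma 4. So it suffices to implement that lemma for arbitrary lengths.

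**Part (c).** The vector $X$ is positive and integral. Dynamic programming over the budgets $0,\dots,B^i$ finds, for every $t\in Q$, a pair $(z,P)$ minimizing $a(z)+w(P)$ over the $i$-light walks $P$ in $G[Q]$ from $z$ to $t$. This takes $O(h\operatorname{vol}(Q))$ time and $O(hn)$ space. Return $g(t)=a(z)+d_{i,1}(z,t)$, which is at most that minimum by (I1).

Sessions become slower by a factor of at most $h$. The update time is now $B^{O(1)}m(n^2/q^2+q)$. Take $q=n^{2/3}/\log n$.

**Part (b).** Keep the rounds, centres and seeds of Lemma 4, but replace the priority queue as follows. Process the centres of $Z_l$ in a fresh, uniformly random order. For a centre $z$, search $G[Q]$ from its seeds. When the search first reaches $v$, accept $(z,v)$ if fewer than $B$ centres previously accepted at $v$ in this round have key at most $\operatorname{key}_l(z,v)$. Continue the search from $v$ only if the pair is accepted. At the end of the round, $C(v)$ consists of the $B$ accepted centres with smallest keys, or all of them if there are fewer.

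Consider a good seed $(z,v_j)$. Either $z$ is accepted along the whole rest of $P$, or it is rejected at some $v_{j'}$. In the latter case $C(v_{j'})$ is full, and all its keys are at most $\operatorname{key}_l(z,v_{j'})\le\lambda_{j'}$. So the next round has a good seed. Correctness follows as before, for every order.

It remains to bound the number of acceptances at a vertex $v$. Let $A$ be the set of unprocessed centres that would be accepted at $v$ if processed next. This set only shrinks. Conditioned on the past and on the next centre being accepted at $v$, that centre is uniform in $A$.

Fix a moment at which $A=A_0$. Let $A_1$ consist of the $\lceil|A_0|/2\rceil$ members of $A_0$ with smallest keys at $v$. While $|A|>\frac34|A_0|$, each acceptance comes from $A_1$ with probability at least $1/4$. After $B$ acceptances from $A_1$, no member of $A_0\setminus A_1$ can be accepted, so $|A|\le|A_0|/2$. By a Chernoff bound, $|A|$ falls to at most $\frac34|A_0|$ within $8B$ acceptances, except with probability $e^{-\Omega(B)}$.

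Hence every vertex accepts $O(B\log n)$ centres per round, except with probability $n^{O(1)}e^{-\Omega(B)}$. This gives the time bound of Lemma 4. The input of each call is fixed before its random choices are made, so the bound holds against an adaptive adversary. A union bound covers all calls in a job. If a job nevertheless exceeds its time budget, we finish it at its deadline, so the answers are always correct. ∎
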